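\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem*{dlemma}{Density Lemma}
\newtheorem*{again}{Theorem 4}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{remark}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}

\begin{center}
{\LARGE\bf Free Quotients of Mapping Class Groups}
\end{center}
\begin{center}
Claude\\
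Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, for all sufficiently large $g$, no subgroup of finite index in
the mapping class group of a closed surface of genus $g$ maps onto a nonabelian
free group. The underlying geometric statement is that a finite \'etale cover
of the moduli space $\M_g$ has no nonconstant rational map to a curve of genus
at least two, or to any compact ball quotient. It follows that the finite
\'etale covers of the spaces $\M_g$ do not dominate all varieties over
$\overline{\Q}$.
\end{abstract}

\section*{Introduction}

By Belyi's theorem \cite{Be}, every curve over $\overline{\Q}$ is birational to
a finite \'etale cover of the moduli space $\M_{0,4}$. Bogomolov and
Husem\"oller proposed that the finite \'etale covers of moduli spaces of curves
should likewise dominate all varieties over $\overline{\Q}$ (see \cite{BH} and
\cite{BT}). Their proposal allows marked points. Without marked points, a
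difficulty appears already for targets of dimension one: can a finite \'etale
cover of $\M_g$ dominate \emph{any} curve of genus at least two?

This is a question about the mapping class group $\Mod_g$ of a closed oriented
surface $S$ of genus $g$. A group is called \emph{large} if some subgroup of
finite index maps onto a nonabelian free group, and a cover as above exists if
and only if $\Mod_g$ is large. The group $\Mod_2$ is large \cite{Ko}. For
$g\geq 3$, Ivanov \cite{Iv} asked whether a subgroup of finite index can even
map onto $\Z$. It cannot if it contains the Torelli group (Hain \cite{Ha}), or
certain terms of the lower central series of that group (Ershov and He
\cite{EH}). Putman and Wieland \cite{PW} related the general question to the
homology of finite covers of $S$. For arbitrary subgroups of finite index,
nonabelian free quotients had not, to our knowledge, been excluded in any
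genus.

\begin{mainthm}
There is an integer $g_0$ with the following property. Let $U$ be a smooth
complex projective variety. Assume that $U$ is aspherical, and that the
centraliser of every nontrivial element of $\pi_1(U)$ is cyclic. If
$g\geq g_0$, then every rational map to $U$ from a connected finite \'etale
cover of $\M_g$ is constant.
\end{mainthm}

The hypotheses hold if $U$ has a metric of negative sectional curvature. In
particular they hold for curves of genus at least two, and for compact
quotients of the complex ball by torsion-free lattices.

\begin{mainthm}
If $g\geq g_0$, then $\Mod_g$ is not large.
\end{mainthm}

\begin{mainthm}
There is a smooth projective variety over $\overline{\Q}$ that is not dominated
by a finite \'etale cover of $\M_g$ for any $g\geq 2$.
\end{mainthm}

The closest geometric precedent is the theorem of Gibney, Keel and Morrison
\cite{GKM} that $\Mb_g$ itself has no nontrivial fibration. Like them, we study
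a morphism through the boundary strata that it contracts, and we use the
inequalities for nef divisors recorded in their paper. On a finite cover,
however, a stratum of $\Mb_g$ has an uncontrolled number of preimages, and a
morphism may contract some of these and not others. We therefore estimate the
\emph{proportion} that is not contracted, from above and from below,
independently of the cover.

Assume from now on that $g\geq 7$. A \emph{tail} is an isotopy class of
subsurfaces of $S$ of genus three with one boundary component. Two tails are
\emph{disjoint} if they have disjoint representatives. Let
$\Gamma\subset\Mod_g$ have finite index, and let $\A$ be a $\Gamma$-invariant
set of tails. The \emph{density} of $\A$ is the proportion of cosets
$\Gamma\sigma$ for which $\sigma T\in\A$, where $T$ is a fixed tail. It does
not depend on $T$, because $\Mod_g$ permutes the tails transitively.

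If no two members of $\A$ are disjoint, then its density is at most
$1/\lfloor g/3\rfloor$, since $S$ contains $\lfloor g/3\rfloor$ disjoint tails.
Our upper bound is a strengthening of this remark.

\begin{dlemma}
For every $K$ there is a constant $C$ such that the following holds for all
$g\geq C$. If $\A$ is a set of tails that is invariant under a subgroup of
finite index in $\Mod_g$, and no two members of $\A$ are disjoint, then the
density of $\A$ is at most $Cg^{-K}$.
\end{dlemma}

For the lower bound, assume that $\Gamma$ is normal and acts trivially on
$H_1(S,\Z/3)$. Let $X$ be the normalisation of $\Mb_g$ in the cover of $\M_g$
defined by $\Gamma$. Pinching the boundary of a tail $T$ gives an irreducible
divisor $E_T\subset X$, whose normalisation is finite over
$\Mb_{3,1}\times\Mb_{g-3,1}$. We say that a nef divisor $D$ on $X$ \emph{sees}
$T$ if $D$ is not numerically trivial on the general fibre of the projection of
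this normalisation to $\Mb_{g-3,1}$. The tails seen by $D$ form a
$\Gamma$-invariant set.

\begin{mainthm}
There is an absolute constant $c>0$ such that, for every nef Cartier divisor
$D$ on $X$ that is not numerically trivial, the set of tails seen by $D$ has
density at least $cg^{-20}$.
\end{mainthm}

Thus, for large $g$, every such $D$ sees two disjoint tails. Mapping classes
supported on disjoint tails commute, and Theorem~1 follows from this.

The method has its limits. We have not computed $g_0$, and nothing is proved
for $3\leq g<g_0$. Ivanov's question about quotients $\Z$ is not answered here.
Nor is the conjecture of Bogomolov and Husem\"oller: Theorem~3 shows only that
the marked points cannot be omitted from it.

The Density Lemma is proved in the first section, using only the classification
of surfaces and a counting argument. The second section proves Theorem~4 by the
Hodge index theorem and Mirzakhani's estimates for Weil--Petersson volumes.
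These two sections are independent of each other. Theorems~1--3 are deduced in
the third.

\section{The density lemma}

In this section, all surfaces are oriented, all embeddings and homeomorphisms
preserve orientation, and homology has rational coefficients. A \emph{bordered
surface} is a compact surface without closed components; it may be disconnected
or empty. A subspace $W$ of a surface $P$ is \emph{independent} in $P$ if
$H_1(W)\to H_1(P)$ is injective.

We denote by $\A$ a $\Gamma$-invariant set of tails, no two of which are
disjoint. \emph{All probabilities refer to a coset $\Gamma\sigma$ chosen
uniformly at random.} A tail $T$ is \emph{active} if $\sigma T\in\A$.

\begin{remark}\label{embed}
A bordered surface $P$ with $b_1(P)\leq g$ has an embedding in $S$ with
independent image, and any two such embeddings differ by a homeomorphism of
$S$. Indeed, the exact sequence
\[
0\to H_2(S)\to H_2(S,P)\to H_1(P)\to H_1(S)
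\]
shows that $P\subset S$ is independent if and only if $S-P$ is connected.
Uniqueness then follows from the classification of surfaces, applied to the
complement. For existence, suppose that $P$ has $l$ components, $b$ boundary
circles and total genus $h$, so that $b_1(P)=2h+b-l$. Attach to $P$ a connected
surface of genus $g-h-b+l$ with $b$ boundary circles.
\end{remark}

\begin{defn}\label{config}
Fix a trivalent ribbon graph $\Upsilon$ whose thickening has genus three and
one boundary component, for instance the dual of a triangulation with one
vertex of the closed surface of genus three. A \emph{spine} in a surface is an
embedded copy of the ribbon graph $\Upsilon$. A spine in $S$ determines a tail,
and we call the spine active if this tail is active.

A \emph{configuration} is a sequence $\Y=(Y_1,\dots,Y_r)$ of spines in a
surface that meet only in finitely many transverse double points, none of which
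is a vertex. Its \emph{size} is $r$ plus the number of double points. It is
\emph{independent} if $Y_1\cup\dots\cup Y_r$ is so. Two configurations have the
same \emph{type} if a homeomorphism between regular neighbourhoods of their
unions carries one sequence to the other. There are finitely many types of each
size.

Let $p(\Y)$ be the probability that all the spines of an independent
configuration in $S$ of the same type as $\Y$ are active. By
Remark~\ref{embed}, this is defined for large $g$ and does not depend on the
configuration chosen, because right multiplication by a mapping class permutes
the cosets of $\Gamma$. For the empty configuration, $p(\Y)=1$.
\end{defn}

The Density Lemma is the case $r=1$ of the following proposition. The other
values of $r$ are needed for the induction.

\begin{prop}\label{induct}
Let $K\geq 0$ be a multiple of $\frac12$, and let $(Y_1,\dots,Y_r)$ be a
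configuration with $r\geq 1$. There is a constant $C$, depending only on $K$
and the type of the configuration, such that
\[
p(Y_1,\dots,Y_r)\leq C\,g^{-K}\,p(Y_1,\dots,Y_{r-1})
\]
for all $g\geq C$ and all $\Gamma$ and $\A$.
\end{prop}

\begin{notation}\label{nbhd}
Write $\Y=(Y_1,\dots,Y_r)$, $\Y^-=(Y_1,\dots,Y_{r-1})$ and $Y=Y_r$. A regular
neighbourhood $P$ of $Y_1\cup\dots\cup Y_r$ is the union of regular
neighbourhoods $P_0$ of $Y_1\cup\dots\cup Y_{r-1}$ and $N$ of $Y$. Here
$P_0\cap N$ consists of $s$ disjoint squares, one around each double point on
$Y$. When some disjoint open discs are removed from the interior of $N-P_0$,
what remains of $N$ and $P$ is denoted by $N^*$ and $P^*$.
\end{notation}

\begin{proof}[Proof of Proposition~\ref{induct}]
The case $K=0$ is trivial. Assume the statement for $K$ and for all
configurations. We prove it for $K+\frac12$ and the given $\Y$.

Put $R=2K+1$ and $k=\lceil\sqrt g\,\rceil$. Lemma~\ref{many} below gives a
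constant $B$, independent of $g$, a surface $N^*$ obtained by removing at most
$Bk$ discs, and $k^R$ spines $Y^{\bi}\subset N^*$. Let $C_1\geq 1$ be a
constant for which the induction hypothesis holds for all types of size at most
$B$. Put
\[
M=\lceil g^K/C_1\rceil\leq k^R,
\]
and retain $M$ of the indices $\bi$.

Next apply Lemma~\ref{parallel} below with $n=\lceil c_1\sqrt g\,\rceil$. It
gives a bordered surface $Q$ and embeddings $f_1,\dots,f_n:P^*\to Q$. Since
$b_1(N^*)\leq 6+Bk$, we may choose $c_1>0$, independent of $g$, so that
$b_1(Q)\leq g$ for all large $g$. Embed $Q$ in $S$ with independent image.

Let $F$ be the event that $Y_1,\dots,Y_{r-1}$ are all active. It has
probability $p(\Y^-)$. Let $F_{\nu,\bi}\subset F$ be the event that, in
addition, $f_\nu(Y^{\bi})$ is active. By Lemma~\ref{many}(a), this has
probability $p(\Y)$. By Lemma~\ref{many}(b) and the induction hypothesis,
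\[
\Pr(F_{\nu,\bi}\cap F_{\nu,\bj})\leq C_1g^{-K}p(\Y)
\qquad\text{for }\bi\neq\bj .
\]
Put $F_\nu=\bigcup_{\bi}F_{\nu,\bi}$. Because $M-1\leq g^K/C_1$, the first two
terms of inclusion--exclusion give
\[
\Pr(F_\nu)\geq M\,p(\Y)-\tfrac12 M(M-1)\,C_1g^{-K}p(\Y)\geq\tfrac12 M\,p(\Y).
\]
The surfaces $f_\nu(N^*)$ are pairwise disjoint, and two disjoint tails are
never both active. So $F_1,\dots,F_n$ are mutually exclusive events contained
in $F$. Hence $\frac12 nM\,p(\Y)\leq p(\Y^-)$, that is,
\[
p(\Y)\leq 2C_1c_1^{-1}\,g^{-K-1/2}\,p(\Y^-).
\]
It remains to establish the two lemmas.
\end{proof}

\begin{lem}\label{many}
Given $\Y$ and an integer $R\geq 1$, there is a constant $B$ with the following
property. For every $k\geq 2$, one can remove at most $Bk$ discs as in
Notation~\ref{nbhd}, and find spines $Y^{\bi}\subset N^*$ indexed by
$\bi\in\{1,\dots,k\}^R$, such that:
\begin{enumerate}
\item[\rm(a)] each $(\Y^-,Y^{\bi})$ is an independent configuration in $P^*$,
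of the same type as $\Y$;
\item[\rm(b)] if $\bi<\bj$ in the lexicographic order, then $Y^{\bj}$ is
isotopic in $N^*$ to a spine $Y'$ for which $(\Y^-,Y^{\bi},Y')$ is an
independent configuration in $P^*$ of size at most $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Orient the edges of $Y$ so that no vertex is a source or a sink. To do so, join
every vertex to an auxiliary vertex and follow an Euler circuit of the
resulting graph.

The surface $N$ is a union of discs around the vertices of $Y$, the $s$
squares, and finitely many bands joining these. The long sides of the bands lie
in $\partial P$. Identify each band, as an oriented surface, with
$[0,2R+1]\times[0,k+1]$, in such a way that $Y$ runs at height $1$ in the
direction of the first coordinate. Thus greater heights lie to the left of $Y$.

For $\bi=(i_1,\dots,i_R)$, let $\phi_{\bi}$ be the function that is linear
between consecutive integers and takes the values
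\[
1,\ i_1,\ \dots,\ i_R,\ i_R,\ \dots,\ i_1,\ 1
\]
at $0,1,\dots,2R+1$. Let $Y^{\bi}$ agree with $Y$ outside the bands, and be the
graph of $\phi_{\bi}$ in every band. From every band remove discs centred at
the points
\[
(x,\,y+\tfrac12),\qquad x=1,\dots,2R,\quad y=1,\dots,k-1,
\]
so small that their closures miss all the graphs. This defines $N^*$ and $P^*$.
The number of discs is less than $2Rk$ times the number of bands.

An isotopy of $P$ supported in the bands carries $Y$ to $Y^{\bi}$. So
$(\Y^-,Y^{\bi})$ has the type of $\Y$ and is independent in $P$, hence also in
$P^*$. This proves (a).

For (b), put $\theta=\phi_{\bj}-\phi_{\bi}$. The first nonzero term of the
sequence $\theta(0),\dots,\theta(2R+1)$ is positive. So is the last, because
the sequence is a palindrome. For an integer $x$, let $\eta(x)$ be the sign of
the last nonzero term among $\theta(0),\dots,\theta(x)$, or $+1$ if there is
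none. Extend $\eta$ linearly between integers and put
$\phi'=\phi_{\bj}+\varepsilon\eta$, with $\varepsilon>0$ small. The function
$\phi'-\phi_{\bi}$ equals $\varepsilon$ at both ends of the band. It has at
most $2R$ zeros, none at an integer, and changes sign at each. By the choice of
$\eta$:
\begin{itemize}
\item[$(*)$] each of the intervals into which these zeros divide $[0,2R+1]$
contains an integer $x$ with $\theta(x)\neq 0$.
\end{itemize}

In each band, let $Y'$ be the graph of $\phi'$. In each square, let $Y'$ be an
arc parallel to $Y$ and slightly to its left. Now consider a vertex disc. The
tripod of $Y$ cuts it into three sectors, and three endpoints of $Y'$ have been
placed on its boundary. Each lies just counterclockwise of the corresponding
leg if that leg is outgoing, and just clockwise if it is incoming. Some
outgoing leg is followed, counterclockwise, by an incoming leg. The sector
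between them contains two of the endpoints. Put the vertex of $Y'$ in this
sector, join it to these two endpoints within the sector, and join it to the
third by an arc that crosses $Y$ once. The two tripods then meet in a single
point, so their union is a tree.

Two tripods in a disc with the same endpoints are isotopic relative to the
boundary. Hence $Y'$ is isotopic to $Y^{\bj}$ in $N^*$ when $\varepsilon$ is
small. The spine $Y'$ has one double point in each vertex disc, one in each
square, and at most $2R$ in each band. So the size of $(\Y^-,Y^{\bi},Y')$ is
bounded independently of $k$.

Let $W$ be the union of the spines of this configuration, and let $z$ be a
$1$-cycle of the graph $W$ that is homologous to zero in $P^*$. Consider a
band, an interval as in $(*)$, and the integer $x$ that $(*)$ provides. The
removed discs cut the segment $\{x\}\times[0,k+1]$ into $k$ arcs with endpoints
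on $\partial P^*$. The two edges of $W$ over the interval cross two
\emph{different} arcs, and each of these two arcs meets $W$ in that one point
only. Since $z$ has intersection number zero with both arcs, its coefficients
on both edges vanish. Thus $z$ vanishes on all the bands.

The part of $W$ outside the bands consists of the trees in the vertex discs,
and of $Y_1\cup\dots\cup Y_{r-1}$ with some arcs attached, each at one point.
So $z$ is a cycle of $Y_1\cup\dots\cup Y_{r-1}$. This is a subgraph of a graph
onto which $P$ deformation retracts, and $z$ is homologous to zero in $P$.
Therefore $z=0$, which proves (b).
\end{proof}

\begin{lem}\label{parallel}
For every $n\geq 1$ there is a bordered surface $Q\supset P_0$ with
\[
b_1(Q)\leq b_1(P_0)+n\,(b_1(N^*)+s),
\]
and there are embeddings $f_1,\dots,f_n:P^*\to Q$ with independent images, such
that $f_\nu(Y_i)=Y_i$ for all $i<r$ and the surfaces $f_\nu(N^*)$ are pairwise
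disjoint.
\end{lem}

\begin{proof}
Each square of $P_0\cap N^*$ is a segment of a band of $P_0$. Within it choose
$n$ disjoint shorter segments of that band. Take $n$ copies
$N_1^*,\dots,N_n^*$ of $N^*$, and form $Q$ by identifying the squares of
$N_\nu^*$ with the $\nu$-th segments. Sliding along the bands of $P_0$ gives a
homeomorphism $f_\nu:P^*\to P_0\cup N_\nu^*$ that preserves each $Y_i$ with
$i<r$. Each copy of $N^*$ is attached along $s$ disjoint discs. So the
Mayer--Vietoris sequence gives both the bound on $b_1(Q)$ and the independence
of $P_0\cup N^*_\nu$ in $Q$.
\end{proof}

\section{Nef divisors on a finite cover}

Throughout this section, $\Gamma$ is a normal subgroup of finite index in
$\Mod_g$ that acts trivially on $H_1(S,\Z/3)$. Put $G=\Mod_g/\Gamma$ and
$m=3g-3$. If $\T_g$ denotes Teichm\"uller space, then $\T_g/\Gamma$ is a smooth
quasi-projective variety. Its compactification $X$ is a normal projective
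variety, with an action of $G$ and a finite morphism $\pi:X\to\Mb_g$ of degree
$|G|$. Intersection numbers on moduli spaces are those of the stacks.

The result to be proved is the following.

\begin{again}
There is an absolute constant $c>0$ such that, for every nef Cartier divisor
$D$ on $X$ that is not numerically trivial, the set of tails seen by $D$ has
density at least $cg^{-20}$.
\end{again}

\begin{notation}\label{boundary}
As a topological space, $X$ is the quotient $\Tb_g/\Gamma$ of the augmented
Teichm\"uller space (see \cite{HV}). The stratum of $\Tb_g$ in which just the
boundary of a tail $T$ is pinched is $\T_{3,1}\times\T_{g-3,1}$, and $E_T$ is
the closure of its image in $X$. The assignment $T\mapsto E_T$ identifies the
$\Gamma$-orbits of tails with the irreducible components of
$\pi^{-1}(\Delta_3)$. The group $G$ permutes these components transitively. So
the density of a $\Gamma$-invariant set of tails is the corresponding
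proportion of components, and $\pi^*\delta_3=e\sum E$ for a single integer $e$,
the sum being over all the components.

The gluing map $\xi:\Mb_{3,1}\times\Mb_{g-3,1}\to\Mb_g$ is the normalisation of
$\Delta_3$. Its factors have dimensions $7$ and $m-8$. Let $\kappa$, $\kappa'$
and $\kappa''$ be the classes $\kappa_1$ of $\Mb_g$ and of the two factors, and
let $\psi'$ and $\psi''$ be the cotangent classes of the factors. We use the
same letters for their pull-backs. Put
\[
v=\int_{\Mb_g}\kappa^m,\qquad
w=\int_{\Mb_{g-3,1}}(\kappa'')^{m-8},\qquad
\Theta=\int_{\Mb_{3,1}\times\Mb_{g-3,1}}(\kappa'+\kappa'')^{m-1}.
\]
\end{notation}

\begin{remark}\label{facts}
We shall use the following known facts.
\begin{enumerate}
\item[(a)] The classes $\lambda,\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$
form a basis of the rational N\'eron--Severi group of $\Mb_g$. The classes
$\lambda$, $\psi'$ and the boundary classes form a basis of that of $\Mb_{3,1}$
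(see \cite{AC}).
\item[(b)] If $a\lambda-\sum b_i\delta_i$ is nef on $\Mb_g$, then $b_i\geq 0$
for all $i$. These are among Faber's inequalities
(see \cite[Theorem~2.1]{GKM}).
\item[(c)] The class $\kappa=12\lambda-\sum\delta_i$ is ample, and
$\kappa-\lambda$ is nef (see \cite{CH}).
\item[(d)] We have $\xi^*\kappa=\kappa'+\kappa''$, so $\kappa'$ and $\kappa''$
are ample on their factors. The classes $\kappa'-\psi'$ and $\kappa''-\psi''$
are the pull-backs of $\kappa_1$ from $\Mb_3$ and $\Mb_{g-3}$, and so are nef.
The conormal bundle of $\xi$ is the tensor product of the two cotangent lines
(see \cite{ACG}).
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem 4]
For real Cartier divisor classes $x,y$ on $X$, put
\[
q(x,y)=\frac{1}{|G|}\int_X x\cdot y\cdot\kappa^{m-2}.
\]
Then $q(\kappa,\kappa)=v$. By the Hodge index theorem, $q$ is negative
semidefinite on the orthogonal complement of $\kappa$. Suppose that $q(x,x)$,
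$q(y,y)$, $q(x,\kappa)$ and $q(y,\kappa)$ are all nonnegative, and write
$x=\alpha\kappa+x_0$ and $y=\beta\kappa+y_0$ with $x_0,y_0$ orthogonal to
$\kappa$. Then $-q(x_0,x_0)\leq\alpha^2v$ and $-q(y_0,y_0)\leq\beta^2v$, so
$q(x_0,y_0)\leq\alpha\beta v$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{hodge}
q(x,y)\leq 2\,q(x,\kappa)\,q(y,\kappa)/v .
\end{equation}

The average of the $G$-translates of $D$ is the pull-back of a nef class
$\overline D=a\lambda-\sum b_i\delta_i$ on $\Mb_g$. By Remark~\ref{facts}(b)
and (c),
\begin{equation}\label{upper}
0<q(D,\kappa)=\int_{\Mb_g}\overline D\,\kappa^{m-1}
\leq a\int_{\Mb_g}\lambda\,\kappa^{m-1}\leq a\,v .
\end{equation}
Here $a>0$ follows from the first two inequalities, since $\lambda$ is nef.

Let $p$ be the density of the set of tails seen by $D$. Put $V=e\sum' E$, where
$\sum'$ runs over the components corresponding to these tails. By
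Lemma~\ref{normal} below, $V$ is a Cartier divisor. Let $\tilde E$ denote the
normalisation of $E$. For every class $\gamma$ of top degree on
$\Mb_{3,1}\times\Mb_{g-3,1}$ we have
\[
\frac{e}{|G|}\sum\nolimits'\int_{\tilde E}\gamma=p\int\gamma .
\]
This formula, together with Lemma~\ref{normal} and Remark~\ref{facts}(d), gives
\begin{equation}\label{self}
q(V,\kappa)=p\,\Theta,\qquad
q(V,V)\geq-p\int(\psi'+\psi'')(\kappa'+\kappa'')^{m-2}\geq-p\,\Theta .
\end{equation}

We next bound $q(D,V)$ from below. For every component $E$ put
\[
d(E)=\frac{e}{|G|}\int_{\tilde E}D\,(\kappa')^6(\kappa'')^{m-8}.
\]
This is a positive multiple of the degree of $D\,(\kappa')^6$ on a general
fibre of $\tilde E\to\Mb_{g-3,1}$. So $d(E)=0$ unless $E$ occurs in $V$.
Expanding $(\kappa'+\kappa'')^{m-2}$, and noting that all the classes involved
are nef, we get
\[
q(D,V)\geq\sum\nolimits' d(E)=\sum d(E).
\]
The last sum does not change when $D$ is replaced by a $G$-translate, or by the
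average of these translates. It therefore equals
$w\int_{\Mb_{3,1}}D'(\kappa')^6$, where $D'$ is the restriction of
$\xi^*\overline D$ to the first factor.

The class $D'$ is nef. Its coefficient of $\lambda$ in the basis of
Remark~\ref{facts}(a) is $a$, because the $\delta_i$ restrict to combinations
of $\psi'$ and boundary classes. The linear form $L\mapsto\int L(\kappa')^6$ is
positive on the nonzero elements of the nef cone of $\Mb_{3,1}$. By
compactness, there is an absolute constant $c_2>0$ such that, on this cone, the
form is at least $c_2$ times the coefficient of $\lambda$. Thus
\begin{equation}\label{lower}
q(D,V)\geq c_2\,a\,w .
\end{equation}

Now put $y=V+t\kappa$ with $t=\sqrt{p\Theta/v}$. By (\ref{self}), we have
$q(y,y)\geq 0$ and $q(y,\kappa)=p\Theta+\sqrt{p\Theta v}$. Also
$q(D,D)\geq 0$, because $D$ is nef. From (\ref{hodge}), (\ref{upper}) and
(\ref{lower}),
\[
c_2\,a\,w\leq q(D,V)\leq q(D,y)\leq 2a\left(p\,\Theta+\sqrt{p\,\Theta\,v}\right).
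\]
Divide by $aw$ and apply Lemma~\ref{volume} below. Since $p\leq 1$, we obtain
\[
c_2\leq 2C_2\left(p\,g^7+\sqrt p\,g^{10}\right)\leq 4C_2\sqrt p\,g^{10}.
\]
This proves the theorem, granted the two lemmas that follow.
\end{proof}

\begin{remark}\label{local}
We recall the local structure of $X$ (see \cite{ACG} or \cite{HV}). Let $x\in X$
lie over a stable curve with $l$ nodes. The versal deformation space of the
curve is a polydisc $\Omega$ with coordinates $t_1,\dots,t_m$, where $t_i$
smooths the $i$-th node for $i\leq l$. Because $\Gamma$ acts trivially on
$H_1(S,\Z/3)$, the stabiliser in $\Gamma$ of a point of $\Tb_g$ over $x$
consists of products of Dehn twists about the pinched curves. A neighbourhood
of $x$ is therefore the normalisation of $\Omega$ in a connected finite
unramified cover of $\{t_1\cdots t_l\neq 0\}$. Such a cover is dominated by one
that extracts roots of $t_1,\dots,t_l$. It follows that this neighbourhood is
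the quotient of a polydisc by a finite group, and that each of
$t_1,\dots,t_l$ has an irreducible zero set in it.
\end{remark}

\begin{lem}\label{normal}
Let $V=e\sum' E$, the sum being over any set of components of
$\pi^{-1}(\Delta_3)$. Then $V$ is a Cartier divisor. For every component $E$ of
$V$, the class $V+\psi'+\psi''$ on $\tilde E$ is effective.
\end{lem}

\begin{proof}
In the notation of Remark~\ref{local}, $\pi^*\delta_3$ is locally the divisor
of the product of those $t_i$ whose nodes cut off a subcurve of genus three.
Their zero sets are irreducible and distinct. So $V$ is locally the divisor of
a subproduct $\prod_{i\in I}t_i$, and is Cartier.

Let $\mathcal L$ be the pull-back to $\tilde E$ of the conormal bundle of
$\xi$; its class is $\psi'+\psi''$. Over the open set where the curve has only
one node, there is a canonical isomorphism
$\mathcal O(-V)|_{\tilde E}\to\mathcal L$. Consider any point of $\tilde E$,
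lying on the branch $t_1=0$, say. Near it, $\mathcal L$ is generated by $dt_1$,
and the isomorphism sends the generator $\prod_{i\in I}t_i$ to
$\bigl(\prod_{i\in I,\,i\neq 1}t_i\bigr)dt_1$. It therefore extends to a
nonzero homomorphism on the whole of $\tilde E$.
\end{proof}

\begin{lem}\label{volume}
There is an absolute constant $C_2$ such that $\Theta\leq C_2\,g^7w$ and
$v\leq C_2\,g^{13}w$.
\end{lem}

\begin{proof}
The first inequality holds because
$\Theta=\binom{m-1}{7}\,w\int_{\Mb_{3,1}}(\kappa')^7$. For the second, let
\[
V_{g,n}=\frac{(2\pi^2)^{3g-3+n}}{(3g-3+n)!}\int_{\Mb_{g,n}}\kappa_1^{3g-3+n}
\]
be the Weil--Petersson volume. Mirzakhani \cite[Theorem~1.2]{Mi} proved that,
for each fixed $n\geq 0$,
\[
\frac{V_{g,n+1}}{2g\,V_{g,n}}=4\pi^2+O(1/g),\qquad
\frac{V_{g,n}}{V_{g-1,n+2}}=1+O(1/g).
\]
Hence $V_{g,0}=O(V_{g-3,6})=O(g^5V_{g-3,1})$. As $m!/(m-8)!=O(g^8)$, we get
$v=O(g^{13}w)$.
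\end{proof}

\section{Maps to aspherical varieties}

By the Density Lemma with $K=21$ and by Theorem~4, there is an integer
$g_0\geq 7$ for which the next statement holds. This is the $g_0$ of the
introduction.

\begin{cor}\label{two}
Let $g\geq g_0$, and let $\Gamma$ and $X$ be as in Section~2. Every nef Cartier
divisor on $X$ that is not numerically trivial sees two disjoint tails.
\end{cor}

\begin{proof}[Proof of Theorem 1]
After passing to a further cover, we may assume that the given map is a
rational map $u$ from $X$ to $U$, with $\Gamma$ and $X$ as in Section~2. Since
$\pi_2(U)=0$, the variety $U$ contains no rational curves. Every meromorphic
map from a complex manifold to $U$ is therefore holomorphic. By
Remark~\ref{local}, $X$ is locally a finite quotient of a manifold. So $u$ is a
morphism $X\to U$.

Suppose that $u$ is not constant, and let $D$ be the pull-back of an ample
divisor. Then $D$ is nef and is not numerically trivial. By
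Corollary~\ref{two}, it sees two disjoint tails $T_1$ and $T_2$.

The space $\Tb_g$ is the Weil--Petersson completion of $\T_g$, which is a
CAT(0) space (see \cite{Wo}). In particular it is simply connected and locally
path connected. So the composite $\Tb_g\to X\to U$ lifts to a map $\tilde u$ to
the universal cover $\tilde U$, equivariant for a homomorphism
$\rho:\Gamma\to\pi_1(U)$. For a tail $T$, let $\Gamma_T\subset\Gamma$ be the
subgroup of mapping classes supported in $T$. By Lemma~\ref{cyclic} below,
neither $\rho(\Gamma_{T_1})$ nor $\rho(\Gamma_{T_2})$ is cyclic. But these two
groups commute, so the second lies in the centraliser of a nontrivial element
of the first. This contradicts the hypothesis on $\pi_1(U)$.
\end{proof}

\begin{lem}\label{cyclic}
If $\rho(\Gamma_T)$ is cyclic (possibly trivial), then $D$ does not see $T$.
\end{lem}

\begin{proof}
The group $\Gamma_T$ acts on the stratum $\T_{3,1}\times\T_{g-3,1}$ of $T$
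through the first factor. It does so by way of a subgroup of finite index in
the mapping class group of that factor. This subgroup is torsion-free, since it
acts trivially on homology modulo $3$. Thus $Z=\T_{3,1}/\Gamma_T$ is a smooth
connected quasi-projective variety.

For $y\in\T_{g-3,1}$, the slice $\T_{3,1}\times\{y\}$ gives a continuous map
$j_y:Z\to X$. It lifts a morphism $Z\to\Mb_g$ along the finite morphism $\pi$,
and $Z$ is normal, so $j_y$ is a morphism. The components of a general fibre of
$\tilde E_T\to\Mb_{g-3,1}$ map onto the closures of sets $j_y(Z)$. It suffices,
then, to show that every $u\circ j_y$ is constant.

By means of $\tilde u$, the map $u\circ j_y$ lifts to the covering space
$U'=\tilde U/\rho(\Gamma_T)$. Since $U$ is aspherical and $\rho(\Gamma_T)$ is
cyclic, $H^2(U',\Q)=0$. Let $C\to Z$ be a morphism from a smooth connected
curve, and let $\overline C\to U$ be the extension of $C\to U$ to the smooth
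completion. As $\pi_1(C)\to\pi_1(\overline C)$ is surjective, this extension
also lifts to $U'$. An ample divisor of $U$ thus has degree zero on
$\overline C$, and $C\to U$ is constant. This holds for every $C$, so
$u\circ j_y$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Suppose that a subgroup $\Gamma$ of finite index maps onto a nonabelian free
group $F$. After shrinking both groups, we may assume that $\Gamma$ is
torsion-free. It is then the fundamental group of the smooth quasi-projective
variety $H=\T_g/\Gamma$. Consider
\[
\Sigma=\{\chi\in\operatorname{Hom}(\Gamma,\C^*):H^1(\Gamma,\C_\chi)\neq 0\}.
\]
Every character $\chi$ of $F$ has $H^1(F,\C_\chi)\neq 0$, and inflation is
injective on $H^1$. So $\Sigma$ has an irreducible component of positive
dimension that contains the trivial character. By Arapura's theorem
\cite[Section~V]{Ar}, every such component is pulled back along a surjective
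morphism $H\to C$, where $C$ is a smooth curve of negative Euler
characteristic.

The curve $C$ has a connected finite \'etale cover $C'$ whose smooth completion
$U$ has genus at least two. A connected component of $H\times_CC'$ is a finite
\'etale cover of $\M_g$ with a nonconstant map to $U$. This contradicts
Theorem~1.
\end{proof}

\begin{remark}
Every subgroup of a right-angled Artin group is abelian or maps onto a
nonabelian free group \cite{AM}. So Theorem~2 implies that, for $g\geq g_0$,
every homomorphism from a subgroup of finite index in $\Mod_g$ to a
right-angled Artin group has abelian image.
\end{remark}

\begin{proof}[Proof of Theorem 3]
Let $U$ be a compact quotient of the complex ball of dimension $3g_0$ by a
torsion-free lattice; such quotients exist by \cite{Bo}. It is a smooth
projective variety with ample canonical bundle. It is rigid \cite{CV}, and is
therefore defined over $\overline{\Q}$. For $g<g_0$, a cover of $\M_g$ has
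smaller dimension than $U$. For $g\geq g_0$, every rational map from such a
cover to $U$ is constant, by Theorem~1.
\end{proof}

\begin{thebibliography}{GKM}

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, \emph{The Picard groups of the
moduli spaces of curves}, Topology {\bf 26} (1987), 153--171.

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry
of Algebraic Curves, Volume II}, Grundlehren der mathematischen Wissenschaften
{\bf 268}, Springer-Verlag, 2011.

\bibitem[AM]{AM} Y. Antol\'in and A. Minasyan, \emph{Tits alternatives for
graph products}, J. Reine Angew. Math. {\bf 704} (2015), 55--83.

\bibitem[Ar]{Ar} D. Arapura, \emph{Geometry of cohomology support loci for
local systems I}, J. Algebraic Geom. {\bf 6} (1997), 563--597.

\bibitem[Be]{Be} G.V. Belyi, \emph{On Galois extensions of a maximal cyclotomic
field}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 43} (1979), 267--276.

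\bibitem[BH]{BH} F. Bogomolov and D. Husem\"oller, \emph{Geometric properties
of curves defined over number fields}, preprint, Max-Planck-Institut f\"ur
Mathematik, 2000.

\bibitem[Bo]{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric
spaces}, Topology {\bf 2} (1963), 111--122.

\bibitem[BT]{BT} F. Bogomolov and Yu. Tschinkel, \emph{Unramified
correspondences}, Contemp. Math. {\bf 300}, Amer. Math. Soc., 2002, 17--25.

\bibitem[CH]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to
families of stable varieties, with applications to the moduli space of curves},
Ann. Sci. \'Ecole Norm. Sup. {\bf 21} (1988), 455--475.

\bibitem[CV]{CV} E. Calabi and E. Vesentini, \emph{On compact, locally
symmetric K\"ahler manifolds}, Ann. of Math. {\bf 71} (1960), 472--507.

\bibitem[EH]{EH} M. Ershov and S. He, \emph{On finiteness properties of the
Johnson filtrations}, Duke Math. J. {\bf 167} (2018), 1713--1759.

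\bibitem[GKM]{GKM} A. Gibney, S. Keel and I. Morrison, \emph{Towards the ample
cone of $\overline M_{g,n}$}, J. Amer. Math. Soc. {\bf 15} (2002), 273--294.

\bibitem[Ha]{Ha} R. Hain, \emph{Torelli groups and geometry of moduli spaces of
curves}, in ``Current topics in complex algebraic geometry'', MSRI Publ.
{\bf 28}, Cambridge University Press, 1995, 97--143.

\bibitem[HV]{HV} V. Hinich and A. Vaintrob, \emph{Augmented Teichm\"uller
spaces and orbifolds}, Selecta Math. {\bf 16} (2010), 533--629.

\bibitem[Iv]{Iv} N.V. Ivanov, \emph{Fifteen problems about the mapping class
groups}, Proc. Sympos. Pure Math. {\bf 74}, Amer. Math. Soc., 2006, 71--80.

\bibitem[Ko]{Ko} M. Korkmaz, \emph{On cofinite subgroups of mapping class
groups}, Turkish J. Math. {\bf 27} (2003), 115--123.

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and
random hyperbolic surfaces of large genus}, J. Differential Geom. {\bf 94}
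(2013), 267--300.

\bibitem[PW]{PW} A. Putman and B. Wieland, \emph{Abelian quotients of subgroups
of the mapping class group and higher Prym representations}, J. London Math.
Soc. {\bf 88} (2013), 79--96.

\bibitem[Wo]{Wo} S. Wolpert, \emph{Geometry of the Weil--Petersson completion
of Teichm\"uller space}, Surveys in Differential Geometry {\bf VIII},
International Press, 2003, 357--393.

\end{thebibliography}
\end{document}
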